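\documentclass{amsart}
\usepackage{amsmath,amssymb}

\title[Natural radii for Picard--Fuchs equations]
{Natural radii of $p$-adic convergence for Picard--Fuchs equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{eg}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\Gal}{\mathrm{Gal}}

\begin{document}

\begin{abstract}
We give the optimal lower bound for the $p$-adic radius of convergence of
solutions of Picard--Fuchs equations, with no hypothesis on the reduction of
the underlying family. If the cohomology has rank $n$ and $p>n+1$, the
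solutions converge up to the nearest singularity. For smaller $p$ the loss
is at most an explicit factor depending only on $p$ and $n$. This extends a
theorem of Dwork and Robba from algebraic functions to periods. The same
bound holds for de Rham local systems. We deduce that the leading coefficient
of a Picard--Fuchs operator controls the denominators of its other
coefficients, and we prove an Eisenstein theorem for periods with an explicit
constant.
\end{abstract}

\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

Fix a prime $p$, normalize $|p|=p^{-1}$, and put $\omega=p^{-1/(p-1)}$.
Over the complex numbers, a solution of a linear differential equation
converges up to the nearest singularity. Over a $p$-adic field this fails
even for the algebraic function $(1+z)^{1/p}$. Dwork and Robba \cite{DR79}
proved that algebraic functions of degree less than $p$ do have this
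\emph{natural} radius of convergence, and they pointed to the analogous
question for solutions of linear differential equations. We answer that
question for the equations which come from geometry.

Let $k$ be a field of characteristic $0$. Consider the differential modules
\begin{equation}\label{eq:GM}
\varepsilon H^i_\dR(X/k(z))
\end{equation}
with their Gauss--Manin connection, where $X$ is smooth and proper over
$k(z)$, and $\varepsilon\in\Q[\Delta]$ is an idempotent for a finite group
$\Delta$ of automorphisms of $X$ (for instance $\varepsilon=1$). We call a
differential module over $k(z)$ \emph{$n$-geometric} if, after a finite
extension of $k$, it is a successive extension of subquotients of modules
\eqref{eq:GM} of dimension at most $n$. We use the same word for a system or
an operator which defines such a module. With $\phi$ denoting Euler's
function, put
$$
a_p(n)=\max\{a\geq0\mid \phi(p^a)\leq n\},\qquad
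r_p(n)=\begin{cases}1&(p>n+1),\\ p^{-a_p(n)}\,\omega&(p\leq n+1).\end{cases}
$$
Note that $a_p(n)=0$ exactly when $p>n+1$. Our main theorem is the following.
Poles are always counted over an algebraic closure.

\begin{thm}\label{thm:main}
Let $k$ be any complete valued extension of $\Q_p$, let $\rho>0$, and let
$$
\frac{dY}{dz}=GY,\qquad G\in\Mat_d(k(z)),
$$
be an $n$-geometric system.

(1). If $G$ has no pole in $|z|<\rho$, then the solution $U(z)$ with
$U(0)=1$ converges on $|z|<r_p(n)\,\rho$.

(2). If $zG$ has no pole in $|z|<\rho$ and its value $A$ at $0$ is
nilpotent, then in the solution $U(z)z^A$ with $U(0)=1$ the power series $U$
converges on $|z|<r_p(n)^d\,\rho$.

(3). The constant in (1) is optimal for every $p$ and $n$. The constant in
(2) is optimal when $p$ is odd and $d=n=p-1$.
\end{thm}

Thus the radius is natural for every $p>n+1$, however bad the reduction of
$X$ may be. Over a number field all primes can be treated together. Put
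$$
c_n=\prod_p p^{a_p(n)},\qquad C_n=\prod_p r_p(n)^{-1}.
$$
For example $c_2=12$, $C_2^2=1728$, $c_4=120$ and $C_4^4=2^{16}3^65^5$.

\begin{thm}\label{thm:global}
Let $k$ be a number field.

(1). Let $\mathcal L=\sum_{i=0}^d b_i\,(d/dz)^{d-i}$, with $b_i\in k[z]$ and
$0\neq b_0\in\OO_k[z]$, be an $n$-geometric operator. Then
$$
c_n^{\,i}\,b_i\in\OO_k[z]\qquad(1\leq i\leq d).
$$
At every place above a prime $p>n+1$, the reduction of $b_0^{-1}\mathcal L$
is defined and has nilpotent $p$-curvature.

(2). Let $G\in\Mat_d(k(z))$ be $n$-geometric, with $zG$ regular and nilpotent
at $0$, and let $U=\sum_mU_mz^m$ be as in Theorem \ref{thm:main}. Choose
$q\in k^\times$ such that $q/s$ is an algebraic integer for each pole
$s\neq0,\infty$ of $G$. Then there is an integer $B>0$ such that
$$
B\cdot\mathrm{lcm}(1,\dots,m)^{d-1}\,(C_n^d\,q)^m\,U_m
$$
has algebraic integer entries for all $m\geq1$. If $G$ is regular at $0$,
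then $C_n^d$ may be replaced by $C_n$.
\end{thm}

Geometry enters the proofs only through the de Rham comparison theorem, and
there is a version without any family of varieties. By a \emph{$p$-adic
field} we mean a complete discretely valued extension of $\Q_p$ with perfect
residue field. For de Rham local systems and the functor $D_\dR$, see
\cite{Sc,LZ}.

\begin{thm}\label{thm:locsys}
Let $K$ be a $p$-adic field and let $E/\Q_p$ be finite and unramified. Let
$\LL$ be an $\OO_E$-local system of rank $n$ on the open unit disk over $K$
which is de Rham as a $\Z_p$-local system.

(1). $D_\dR(\LL)$ has a basis of horizontal sections on $|z|<r_p(n)$.

(2). For each $\rho<r_p(n)$ there is a finite extension $K'/K$ such that
$\LL$ is semistable at all classical points of the disk $|z|\leq\rho$ over
$K'$.
\end{thm}

The idea is that, on a slightly shrunken generic disk, a de Rham connection
has \emph{finite} monodromy, and that its monodromy representation is defined
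over an \emph{absolutely unramified} field. This leaves little room for wild
monodromy in dimension $n$. The argument runs in four steps:
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item The sharp estimate for such finite monodromy is proved in
\S\ref{ss:finite}.
\item The de Rham case is reduced to it in \S\ref{ss:generic}, by
continuation along Frobenius.
\item The estimate is carried to ordinary points in \S\ref{ss:ordinary} and
to singular points in \S\ref{ss:singular}.
\item The primes are combined in \S\ref{ss:global}.
\end{enumerate}

For a fixed family over a number field and all but finitely many $p$,
nilpotence is due to Katz \cite{Ka70}, and the natural radius is also known
(see \cite[Ch.~V]{An}). There the exceptional primes depend on the family. At
those primes the general estimates depend on the coefficients of the
equation, and we know of no earlier bound in terms of the rank alone for
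families of arbitrary dimension. See \cite{BS} for general equations, and
\cite{DR79,DP,VZ} for algebraic functions. Shimizu \cite{Sh} proved the
conclusion of Theorem \ref{thm:locsys} on an unspecified neighborhood of each
point, and part (2) follows from part (1) by his work. The recent papers
\cite{DMY,Du} use radii of convergence to study potential semistability of de
Rham local systems; we do not need them.

Our main tools are the monodromy theorems of Morita \cite{Mo} and Ohkubo
\cite{Oh} for imperfect residue fields. The use of rationality to restrict
wild inertia goes back to Serre and Tate \cite{ST}. The estimate of
\S\ref{ss:finite} is a differential counterpart of the conductor bound of
Brumer and Kramer \cite{BK}.

\section{Finite monodromy case}

We first collect what we need about radii of convergence. We then bound the
radius of a differential module which is split by a finite Galois extension.

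\subsection{Generic radius of convergence}\label{ss:radius}

Let $F$ be a complete valued extension of $\Q_p$ with a derivation
$\partial$. We say that $F$ is \emph{normalized} if
$|\partial^my|\leq|m!|\,|y|$ for all $y\in F$ and $m\geq0$. The basic example
is the completion $\E_k$ of $k(z)$ for the Gauss norm, with $\partial=d/dz$,
where $k$ is a complete valued extension of $\Q_p$.

Let $M$ be a finite dimensional differential module over a normalized field.
Write a basis as a column $e$, and define matrices $G_m$ by
$\partial^me=G_me$. The associated system is $\partial Y=G_1Y$, and its
solutions satisfy $\partial^mY=G_mY$. The \emph{generic radius} of $M$ is
$$
R(M)=\min\{1,\ \liminf_m|G_m/m!|^{-1/m}\}.
$$
Give $M$ the supremum norm in the basis $e$. By the Leibniz rule, the
operator norm of $\partial^m/m!$ lies between $|G_m/m!|$ and
$\max_{j\leq m}|G_j/j!|$. Hence
\begin{equation}\label{eq:spectral}
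R(M)=\min\{1,\ \omega/|\partial|_{\mathrm{sp},M}\},
\end{equation}
where $|\partial|_{\mathrm{sp},M}$ is the spectral norm. So $R(M)$ does not
depend on the basis, and it is unchanged by extension to a larger normalized
field. For a submodule $M'$ we have $R(M)=\min\{R(M'),R(M/M')\}$
\cite[Lemma 6.2.8]{Ke}.

Let $M$ be a module over $k(z)$ and $\beta>0$. We write $R(M,\beta)$ for the
generic radius for the Gauss norm after the substitution
$z\mapsto\lambda z$, where $\lambda$ lies in an extension of $k$ and
$|\lambda|=\beta$.

The following results are due to Clark, Dwork--Robba \cite{DR80}, Christol,
Christol--Dwork and Kedlaya. We quote them from \cite{Ke}.

\begin{prop}\label{prop:tools}
(i) \cite[Theorem 6.5.3]{Ke}. If $M$ is defined over $\E_k$ by
$\partial^d+f_1\partial^{d-1}+\dots+f_d$, then
$\max\{1,|\partial|_{\mathrm{sp},M}\}=\max_i\{1,|f_i|^{1/i}\}$.

(ii) \cite[Theorem 11.3.2]{Ke}. If $M$ is defined by $G\in\Mat_d(k(z))$
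without poles in $0<|z|<1$, then $-\log R(M,e^{-s})$ is a continuous, convex,
piecewise affine function of $s>0$, with slopes in
$\bigcup_{j=1}^d\frac1j\Z$.

(iii) \cite[\S13.2 and Theorem 13.7.1]{Ke}. Suppose in (ii) that $zG$ is
regular at $0$ with nilpotent value $A$, and let $Uz^A$ be the solution with
$U(0)=1$. Then $U$ has positive radius of convergence. If $\beta<1$ and
$R(M,\beta)=1$, then $U$ converges on $|z|<\beta$.

(iv) \cite[Theorem 18.2.1]{Ke}. Let $N\in\Mat_d(k[[z]])$ be bounded on
$|z|<\beta$, with supremum $|N|_\beta$, and let $N(0)$ be nilpotent. Let
$U=\sum U_mz^m$ satisfy $zU'=NU-UN(0)$ and $U_0=1$. If $U$ and $U^{-1}$
converge on $|z|<\beta$, then
$$
|U_m|\beta^m\leq p^{(d-1)\lfloor\log_pm\rfloor}\max\{1,|N|_\beta\}^{d-1}
\qquad(m\geq1).
$$
\end{prop}

In (iv) the convergence of $U^{-1}$ follows from that of $U$. Indeed,
$\det U$ solves a first order equation without singularities, so it has no
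zeros in the disk.

Now let $M$ have dimension $d$ over $\E_k$, and let $R(M)\geq r$. Applying
(iv) to the Taylor solution $\sum_mG_mT^m/m!$, with $\E_k$ as field of
coefficients, gives
\begin{equation}\label{eq:effective}
|G_m/m!|\,r^m\leq p^{(d-1)\lfloor\log_pm\rfloor}\max\{1,|G_1|\}^{d-1}
\qquad(m\geq1).
\end{equation}
Conversely, for $r\leq1$ these inequalities imply $R(M)\geq r$.

\subsection{Derivations in finite extensions}

In this subsection and the next, $F$ is complete and \emph{discretely}
valued. Its derivation extends uniquely to each finite extension.

\begin{lem}\label{lem:tame}
If $F$ is normalized and $[F_1:F]$ is prime to $p$, then $F_1$ is normalized.
\end{lem}

\begin{proof}
The map $\mathcal T(y)=\sum_m\partial^my\cdot T^m/m!$ is a ring homomorphism
$F_1\to F_1[[T]]$. We must show that $\mathcal T(y)\in y\,\OO_{F_1}[[T]]$.
The extension is tame, so it suffices to treat two cases.

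If it is unramified, write $\OO_{F_1}=\OO_F[\theta]$, where the minimal
polynomial $g$ of $\theta$ satisfies $|g'(\theta)|=1$. The $T$-adic Hensel
lemma gives $\mathcal T(\theta)\in\OO_{F_1}[[T]]$. This proves the claim for
units, and $F_1^\times=F^\times\OO_{F_1}^\times$.

If $F_1=F(\theta)$, where $\theta^e=\pi$ is a uniformizer of $F$ and
$p\nmid e$, then
$\mathcal T(\theta)/\theta=(\mathcal T(\pi)/\pi)^{1/e}\in\OO_F[[T]]$. The
claim follows because $1,\theta,\dots,\theta^{e-1}$ is an orthogonal basis.
\end{proof}

\begin{lem}\label{lem:wild}
Let $[F_1:F]=p$, and suppose that $\partial$ has operator norm at most
$\beta$ on $F$. Then it has operator norm at most $p\beta$ on $F_1$. If $p=2$
and $u\in F_1$ satisfies $\mathrm N_{F_1/F}(u)=1$, then
$|\partial u|\leq\beta$.
\end{lem}

\begin{proof}
There is an orthogonal basis $1,\theta,\dots,\theta^{p-1}$: take for $\theta$
a uniformizer if the ramification index is $p$, and otherwise a lift of a
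generator of the residue extension. Let $g=\sum g_iT^i$ be the minimal
polynomial of $\theta$, and put $\delta=|g'(\theta)|/|\theta|^{p-1}$. We have
$|g_i|\leq|\theta|^{p-i}$, so $\delta\leq1$. Orthogonality gives
$\delta\geq|p|$. From
$$
g'(\theta)\,\partial\theta=-\sum_i(\partial g_i)\theta^i
$$
we get $|\partial\theta|\leq\beta|\theta|/\delta$. Therefore $\partial$ has
norm at most $\beta/\delta\leq p\beta$ on $F_1$.

Let $p=2$ and let $s$ be the nontrivial automorphism. Then
$|s\theta-\theta|=\delta|\theta|$, so $|sh-h|\leq\delta|h|$ for all
$h\in F_1$. By Hilbert's Theorem 90 we can write $u=sh/h$. Thus
$|u-1|\leq\delta$, and $|\partial u|=|\partial(u-1)|\leq\beta$.
\end{proof}

\subsection{Representations over an unramified field}\label{ss:finite}

We use the following theorem of Roquette \cite{Roq}. Every irreducible
character $\chi$ of a finite $p$-group is induced from an irreducible
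character $\psi$ of a subgroup $H$ such that $\Q(\psi)=\Q(\chi)$ and one of
the following holds:
\begin{itemize}
\item $H/\ker\psi$ is cyclic, say of order $p^c$;
\item $p=2$ and $H/\ker\psi$ is dihedral, semidihedral or generalized
quaternion, say of order $2^{c+1}$ with $c\geq2$.
\end{itemize}
In the second case $\psi(1)=2$ and $[\Q(\psi):\Q]=2^{c-2}$. So in both cases
\begin{equation}\label{eq:degree}
\psi(1)\,[\Q(\psi):\Q]=\phi(p^c).
\end{equation}

\begin{prop}\label{prop:finite}
Let $F$ be normalized, and let $F'/F$ be a finite Galois extension with group
$\Gamma$. Assume that $F$ contains the $|\Gamma|$-th roots of unity. Let
$K_0\subset F$ be a subfield killed by $\partial$, with $|K_0^\times|=p^\Z$.
Let $S$ be an $n$-dimensional representation of $\Gamma$ over $K_0$, and let
$\partial$ act on $F'\otimes_{K_0}S$ through $F'$. Then
$$
R\bigl((F'\otimes_{K_0}S)^\Gamma\bigr)\geq r_p(n).
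$$
\end{prop}

\begin{proof}
By Lemma \ref{lem:tame} we may replace $F$ by the fixed field of a Sylow
$p$-subgroup. So assume that $\Gamma$ is a $p$-group. Over
$K_1=K_0(\mu_{|\Gamma|})\subset F$, the representation $S$ is a sum of
absolutely irreducible representations $W$. It suffices to treat each
$M_W=(F'\otimes_{K_1}W)^\Gamma$. If $W$ is trivial, then $R(M_W)=1$.

Suppose that $W$ is nontrivial, and let $\chi$ be the character of its dual
$W^\vee$. The cyclotomic polynomials of $p$-power order are irreducible over
$K_0$, by Eisenstein's criterion. Hence every Galois conjugate of $\chi$ over
$\Q$ occurs in $S^\vee$. Choose $H$, $\psi$ and $c$ as above, and put
$[\Gamma:H]=p^b$. Then $c\geq1$, and \eqref{eq:degree} gives
$$
\phi(p^{b+c})=\chi(1)\,[\Q(\chi):\Q]\leq n .
$$
Thus $1\leq b+c\leq a_p(n)$. In particular, no such $W$ exists if $p>n+1$. By
\eqref{eq:spectral}, it remains to find a norm on $M_W$ for which $\partial$
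has operator norm at most $p^{b+c}$.

A nonzero $\ell\in W^\vee$ defines an $F$-linear map
$j_\ell=1\otimes\ell:M_W\to F'$ which commutes with $\partial$. It satisfies
$g\circ j_\ell=j_{g\ell}$ for $g\in\Gamma$. It is injective, because the
$g\ell$ span $W^\vee$. We use the norm induced from $F'$ for a suitable
$\ell$. Note that for any subgroup $Q\subset\Gamma$, the field $F'^{\,Q}$ is a
tower of extensions of degree $p$ over $F$. By Lemma \ref{lem:wild},
$\partial$ has norm at most $[\Gamma:Q]$ on it.

If $H/\ker\psi$ is cyclic, let $Q=\ker\psi$. If it is dihedral or
semidihedral, let $Q$ be the preimage of a noncentral subgroup of order $2$.
In these cases $[\Gamma:Q]=p^{b+c}$, and $Q$ fixes some $\ell\neq0$. Then
$j_\ell(M_W)\subset F'^{\,Q}$, and we are done.

In the quaternion case, let $H_0\subset H$ be the preimage of a cyclic
subgroup of index $2$, and let $s\in H\setminus H_0$. Choose $\ell$ on which
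$H_0$ acts by a character $\eta$ of order $2^c$ occurring in $\psi$. Then
$j_\ell(M_W)\subset F'^{\,H_0}y$, where $y\neq0$ and $gy=\eta(g)y$ for
$g\in H_0$. Conjugation by $s$ inverts $\eta$, and $\eta(s^2)=-1$. It follows
that
$$
v=(y\cdot sy)^2\in F'^{\,H},\qquad
u=(y/sy)^{2^{c-1}}\in F'^{\,H_0},\qquad u\cdot su=1 .
$$
Since $y^{2^c}=u\,v^{2^{c-2}}$, we have
$$
\frac{\partial y}{y}=\frac1{2^c}\,\frac{\partial u}{u}
+\frac14\,\frac{\partial v}{v}.
$$
Here $|\partial v/v|\leq2^b$. Also $|u|=1$, and $|\partial u|\leq2^b$ by the
second assertion of Lemma \ref{lem:wild}. As $c\geq2$, we obtain
$|\partial y/y|\leq2^{b+c}$. Finally, $\partial$ has norm at most $2^{b+1}$
on $F'^{\,H_0}$, so it has norm at most $2^{b+c}$ on $F'^{\,H_0}y$.
\end{proof}

\section{De Rham case}

We now reduce de Rham representations to Proposition \ref{prop:finite}, and
then derive the three theorems of the introduction.

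\subsection{Review of $p$-adic Hodge theory with imperfect residue field}
\label{ss:review}

Let $L$ be a finite extension of $\E_K$, for some $p$-adic field $K$. Its
residue field has a $p$-basis with one element. The space
$\widehat\Omega^1_L$ of continuous differentials has dimension one. It is
spanned by $dz$, and also by $dw$ for any lift $w$ of a $p$-basis. So a
connection over $L$ is the same as a differential module for $d/dz$.

We use the period rings $B_\st\subset B_\dR$ of \cite{Br,Oh}, which carry
connections. Their horizontal subrings $B^\nabla_\st\subset B^\nabla_\dR$ are
Fontaine's rings for the completed algebraic closure of $L$. In particular
they do not change under finite extension of $L$, and they involve no choice
of Cohen ring. Let $V$ be a de Rham representation of the absolute Galois
group $\Gal_L$, and put $D_\dR(V)=(B_\dR\otimes_{\Q_p}V)^{\Gal_L}$. We need
four facts.

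\smallskip
(A) \emph{Base change.} For an isometric embedding $L\to L'$ of such fields,
$V|_{L'}$ is de Rham, and $D_\dR(V|_{L'})=L'\otimes_LD_\dR(V)$ with the
pulled back connection. Indeed, $B_\dR$ and its connection are functorial in
$L$. One extends scalars in $B_\dR\otimes D_\dR(V)\simeq B_\dR\otimes V$ and
takes invariants.

\smallskip
(B) \emph{Monodromy theorem} (\cite{Mo}, \cite[Main Theorem]{Oh}). After a
finite extension of $L$, the representation $V$ is semistable. Suppose that
it is so over $L$. Let $L_0\subset L$ be the fraction field of the Cohen ring
used to define $B_\st$. Let $w\in\OO_{L_0}^\times$ lift a $p$-basis, and let
$\sigma$ be the Frobenius lift on $L_0$ with $\sigma(w)=w^p$. Then
$D_0=(B_\st\otimes V)^{\Gal_L}$ is an $L_0$-vector space with a connection,
and there are horizontal isomorphisms
$$
L\otimes_{L_0}D_0\simeq D_\dR(V),\qquad \sigma^*D_0\simeq D_0 .
$$
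The second is induced by the Frobenius $\varphi$ of $B_\st$. Its matrix is
$\Pi^{-1}\varphi(\Pi)$, where $\Pi$ is an invertible period matrix.

\smallskip
(C) \emph{Horizontal monodromy theorem} (\cite[\S7]{Oh}). If $D_\dR(V)$ has a
horizontal basis, then $V$ is horizontal semistable over every sufficiently
large finite extension $L'$ of $L$. This means that
$S=(B_\st^\nabla\otimes V)^{\Gal_{L'}}$ satisfies
$$
B_\st^\nabla\otimes_{W(\kappa)[1/p]}S\simeq B^\nabla_\st\otimes_{\Q_p}V .
$$
Here $\kappa$ is the largest perfect subfield of the residue field of $L'$,
and $W(\kappa)[1/p]=(B_\st^\nabla)^{\Gal_{L'}}$.

\smallskip
(D) \emph{Local systems.} Let $\mathcal U$ be an affinoid obtained from the
circle $|z|=1$ over $K$ by removing finitely many residue disks. A de Rham
local system $\LL$ on $\mathcal U$ restricts to a de Rham representation $V$
of $\Gal_{\E_K}$, and $D_\dR(V)=\E_K\otimes D_\dR(\LL)$ as connections. To
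see this, evaluate
$\LL\otimes\OO\mathbb B_\dR\simeq D_\dR(\LL)\otimes\OO\mathbb B_\dR$ on the
universal profinite \'etale cover of $\mathcal U$, and pass to a geometric
point above the Gauss point (cf.\ \cite[\S\S6--7]{Sc}, \cite{Sh}). If $f$ is
a smooth proper algebraic family, then $R^if_*\Q_p$ is de Rham, and its
$D_\dR$ is functorially the $i$-th Gauss--Manin connection
\cite[Theorem 1.10]{Sc}.

\subsection{Local behavior on the generic disk}\label{ss:generic}

Everything else will follow from the next estimate.

\begin{thm}\label{thm:generic}
Let $K$ be a $p$-adic field and let $E/\Q_p$ be finite and unramified. Let
$V$ be an $n$-dimensional $E$-linear representation of $\Gal_{\E_K}$ which is
de Rham over $\Q_p$. Then $R(D_\dR(V))\geq r_p(n)$.
\end{thm}

We begin with a form of Dwork's principle of continuation along Frobenius.

\begin{lem}\label{lem:Frobenius}
Let $V$ be semistable over $L$, and let $w$ be as in (B). Let $F'$ be a
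complete valued field with a bounded derivation $\partial$, and let
$\iota:L\to F'$ be an isometric embedding. Suppose that
$|\iota(w)-\gamma|<1$ for some $\gamma\in F'$ with $\partial\gamma=0$. Then
$F'\otimes_LD_\dR(V)$ has a horizontal basis.
\end{lem}

\begin{proof}
By (B), for every $j\geq0$ our module is isomorphic to the pullback of $D_0$
along the isometric embedding $\iota\sigma^j:L_0\to F'$. Put
$$
\xi=\iota\sigma^j(w)-\gamma^{p^j}=\iota(w)^{p^j}-\gamma^{p^j}.
$$
Let $\nabla_w$ be the action of $d/dw$ on $D_0$. On the pullback we have
$$
\partial(y\otimes v)=\partial y\otimes v+y\,\partial\xi\otimes\nabla_wv .
$$
Fix a basis of $D_0$ and use the supremum norm, for which $\nabla_w$ is
bounded. Since $\xi\to0$ as $j\to\infty$, we can choose $j$ with
$|\xi|\cdot\|\nabla_w\|<\omega$. For each basis vector $v$, the series
$$
\hat v=\sum_{m\geq0}\frac{(-\xi)^m}{m!}\otimes\nabla_w^mv
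$$
then converges, and $|\hat v-1\otimes v|<1$. So the $\hat v$ form a basis.
The series for $\partial\hat v$ telescopes to $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:generic}]
Put $M=D_\dR(V)$, and fix $\rho\in p^\Q$ with $\rho<1$.

\emph{Step 1: shrinking the generic disk.} Embed $\E_K$ in a $p$-adic field
$\tilde K$ which has algebraically closed residue field $\kappa$ and contains
an element $\lambda$ with $|\lambda|=\rho$. For instance, adjoin a compatible
system of $p$-power roots of $z$, complete the maximal unramified extension,
and adjoin a root of $p$. Let $t\in\tilde K$ be the image of $z$. Let $F$ be
the completion of $\tilde K(x)$ for the Gauss norm, with $\partial=d/dx$.

For a nonzero $f\in K[z]$, Taylor's formula gives
$|f(t+\lambda x)-f(t)|\leq\rho|f|<|f|=|f(t)|$. Hence $z\mapsto t+\lambda x$
defines an isometric embedding $\tau:\E_K\to F$, and $\tau$ maps the residue
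field of $\E_K$ into the subfield $\kappa$ of $\kappa(x)$. By (A), the module
$M_F=F\otimes_\tau M$ equals $D_\dR(V|_F)$. Its matrices are
$\lambda^m\tau(G_m)$, so
\begin{equation}\label{eq:shrink}
R(M)\geq\rho\,R(M_F).
\end{equation}

\emph{Step 2: the monodromy is finite.} By (B), $V$ is semistable over a
finite extension $L$ of $\E_K$. Extend $\tau$ to an embedding $\iota$ of $L$
into a finite Galois extension $F'$ of $F$. The residue class of $\iota(w)$
is algebraic over $\kappa$, so it lies in $\kappa$. Lift it to
$\gamma\in\tilde K$. By Lemma \ref{lem:Frobenius}, the module
$F'\otimes_FM_F$ has a horizontal basis.

\emph{Step 3: the field of definition.} By (C), we can enlarge the finite
Galois extension $F'$ so that $V$ is horizontal semistable over it. Put
$\Gamma=\Gal(F'/F)$. Adjoining roots of unity to $\tilde K$ replaces $\Gamma$
by a subgroup, so we may assume that $\mu_{|\Gamma|}\subset\tilde K$.

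The residue field of $F'$ is finite over $\kappa(x)$, so its largest perfect
subfield is $\kappa$. Thus
$$
S=(B_\st^\nabla\otimes V)^{\Gal_{F'}}
$$
is a vector space over $K_0=W(\kappa)[1/p]\subset\tilde K$. The whole group
$\Gal_F$ acts on $B^\nabla_\st$ and fixes $K_0$, so $\Gamma$ acts
$K_0$-linearly on $S$. A basis of $S$ is a horizontal, $\Gal_{F'}$-invariant
basis of $B_\dR\otimes V$. Hence $F'\otimes_{K_0}S=F'\otimes_FM_F$,
compatibly with $\partial$ and $\Gamma$. Therefore
$$
M_F=(F'\otimes_{K_0}S)^\Gamma .
$$

Since $E$ is unramified, $E\otimes_{\Q_p}K_0$ is a product of copies of
$K_0$. Its primitive idempotents split $S$ into $\Gamma$-stable subspaces,
and each has dimension $n$ by the isomorphism in (C). Proposition
\ref{prop:finite} now gives $R(M_F)\geq r_p(n)$. We conclude by letting
$\rho\to1$ in \eqref{eq:shrink}.
\end{proof}

\subsection{Local behavior around an ordinary point}\label{ss:ordinary}

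We pass from the generic disk to an actual disk by Dwork's transfer
principle. For Picard--Fuchs equations we also remove the assumption that the
base field is discretely valued.

\begin{proof}[Proof of Theorem \ref{thm:locsys}]
(1). Restrict to a closed disk of radius $\beta\in p^\Q$ with $\beta<1$.
After a finite extension of $K$, rescale it to the closed unit disk. There
$D_\dR(\LL)$ is free, with a basis $e$ and matrices $G_m$ over
$K\langle z\rangle$. We have $|G_m(0)|\leq|G_m|$. By (D) and Theorem
\ref{thm:generic}, the solution $U=\sum_mG_m(0)z^m/m!$ converges on
$|z|<r_p(n)$. So does $U^{-1}$, and $U^{-1}e$ is a horizontal basis. In the
original coordinate, the formal horizontal sections at $0$ therefore converge
on $|z|<r_p(n)\beta$. Now let $\beta\to1$.

(2). We may increase $\rho$ and extend $K$ so that $\rho=|\lambda|<r_p(n)$
with $\lambda\in K$. The disk is the union of the circles $|z|=\rho$ and
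$|z-\lambda|=\rho$, and the connection is trivial on both by (1). Shimizu
\cite{Sh} proves that a de Rham local system on a circle with trivial
connection becomes horizontal semistable, and so semistable at all classical
points, after a finite extension of $K$.
\end{proof}

\begin{thm}\label{thm:anyfield}
Let $k$ be a complete valued extension of $\Q_p$, and let $M$ be an
$n$-geometric module over $k(z)$. Then $R(M,\beta)\geq r_p(n)$ for all
$\beta>0$.
\end{thm}

\begin{proof}
Being $n$-geometric is preserved by extension of $k$ and by rescaling $z$, so
we may take $\beta=1$. By the behavior of $R$ in exact sequences, we may take
$M$ of the form \eqref{eq:GM}, of dimension $d\leq n$. If $k$ is finite over
$\Q_p$, the claim follows from (D) and Theorem \ref{thm:generic}, applied to
$\varepsilon R^if_*\Q_p$, because $r_p(d)\geq r_p(n)$.

In general, spread $X$ and the action of $\Delta$ out to a smooth proper
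scheme over $\Lambda[z,1/P]$. Here $\Lambda\subset k$ is a finitely generated
$\Q$-algebra and $P\in\Lambda[z]$ is monic. After localizing, we may assume
that the relative de Rham cohomology commutes with base change and that
$\varepsilon H^i_\dR$ is free. Then all $G_m$ have entries in
$\Lambda[z,1/P]$. A homomorphism $\Lambda\to\overline\Q_p$ has image in a
finite extension of $\Q_p$. So the specialized matrices satisfy
\eqref{eq:effective} with $r=r_p(n)$.

Fix $m$. The Gauss norm of a polynomial is the maximum of the absolute values
of its coefficients, and $r^{p-1}$ is an integral power of $|p|$. So the
statement that \eqref{eq:effective} holds at all points of
$\operatorname{Spec}\Lambda$ with values in a given valued field is a first
order sentence in the language of valued fields. The theory of algebraically
closed valued fields of characteristic $(0,p)$ is complete \cite{Rob}. The
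sentence is true in $\overline\Q_p$, hence in $\overline k$. Applying it to
the inclusion $\Lambda\subset k$, for every $m$, gives $R(M,1)\geq r_p(n)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} (1)]
After extending $k$ and rescaling, we may take $\rho=1$. The rational
matrices $G_m$ have no pole in $|z|<1$, so $|G_m(0)|\leq|G_m|$. By Theorem
\ref{thm:anyfield}, $U=\sum_mG_m(0)z^m/m!$ converges on $|z|<r_p(n)$.
\end{proof}

\subsection{Local behavior around a singular point and optimality}
\label{ss:singular}

The singular case follows by a standard convexity argument (cf.\
\cite[\S13.7]{Ke}).

\begin{proof}[Proof of Theorem \ref{thm:main} (2)]
Again take $\rho=1$. Put $h(s)=-\log R(M,e^{-s})$ for $s>0$. By Theorem
\ref{thm:anyfield},
$$
0\leq h(s)\leq-\log r_p(n).
$$
On a small punctured disk, $U$ transforms the system into $zY'=AY$. For the
latter, $G_m/m!=\binom Amz^{-m}$. Since $A$ is nilpotent, $|\binom Am|$ grows
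at most polynomially in $m$. Hence $h(s)=0$ for large $s$.

Let $s_0=\inf\{s>0\mid h(s)=0\}$. By Proposition \ref{prop:tools} (ii), $h$
vanishes for $s>s_0$, and its slopes on $(0,s_0)$ are negative, hence at most
$-1/d$. Thus $s_0/d\leq-\log r_p(n)$. By Proposition \ref{prop:tools} (iii),
$U$ converges on $|z|<e^{-s_0}$, and $e^{-s_0}\geq r_p(n)^d$.
\end{proof}

\begin{eg}\label{eg:sharp}
(i). Let $a=a_p(n)\geq1$. For the cyclic cover $y^{p^a}=1+z$, the part of
$H^0_\dR$ on which $\mu_{p^a}$ acts by faithful characters is cut out by a
rational idempotent, and it has dimension $\phi(p^a)\leq n$. So the first
order equation of $(1+z)^{1/p^a}$ is $n$-geometric. Its only finite pole is
$-1$. Since $|\binom{1/p^a}{m}|=p^{am}/|m!|$, the radius of convergence is
exactly $p^{-a}\omega=r_p(n)$. If $a_p(n)=0$, then $p$ is odd, and
$(1+z)^{1/2}$ has radius exactly $1$.

(ii). Let $p$ be odd, and let $X$ be the Dwork hypersurface
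$$
x_1^p+\dots+x_{p-1}^p+z\,x_p^p=p\,x_1\cdots x_p .
$$
The part of $H^{p-2}_\dR$ fixed by
$\{\zeta\in\mu_p^{\,p}\mid\prod\zeta_i=1\}$ has dimension $p-1$. It is the
hypergeometric module (see \cite{Ka09}) with holomorphic solution
$$
{}_{p-1}F_{p-2}\Bigl(\tfrac1p,\dots,\tfrac{p-1}p;1,\dots,1;z\Bigr)
=\sum_{m\geq0}\frac{(pm)!}{m!^{\,p}}\Bigl(\frac z{p^p}\Bigr)^m .
$$
Its companion system for $z\,d/dz$ satisfies the hypothesis of Theorem
\ref{thm:main} (2) with $\rho=1$. The valuation of $(pm)!/m!^{\,p}$ is the
sum of the $p$-adic digits of $m$. So the series has radius exactly
$p^{-p}=r_p(p-1)^{p-1}$.
\end{eg}

These examples give Theorem \ref{thm:main} (3). \qed

\subsection{Denominators and Eisenstein's theorem}\label{ss:global}

It remains to apply the local estimates at all finite places at once.

\begin{proof}[Proof of Theorem \ref{thm:global}]
Fix a finite place of $\overline\Q$ above $p$, and put $a=a_p(n)$. At this
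place $|c_n|=p^{-a}$ and $|C_n|=r_p(n)$.

(1). Let $M$ be the module defined by $\mathcal L$. By Theorem
\ref{thm:anyfield} and \eqref{eq:spectral}, we have
$|\partial|_{\mathrm{sp},M}\leq\omega/r_p(n)\leq p^a$. Proposition
\ref{prop:tools} (i) gives $|b_i/b_0|\leq p^{ai}$ for the Gauss norm. Hence
$|c_n^{\,i}b_i|\leq|b_0|\leq1$. As the place is arbitrary,
$c_n^{\,i}b_i\in\OO_k[z]$.

If $p>n+1$, then $|b_i/b_0|\leq1$, so the reduction is defined. Moreover
$R(M,1)=1$, so $|G_m|\to0$. Thus a power of the $p$-curvature $\partial^p$
kills a basis of the reduced module.

(2). The matrix $zG$ has no pole in $|z|<|q|$. By Theorem \ref{thm:main} (2),
$U$ converges on $|z|<\beta$, where $\beta=|C_n^dq|$. A rational function
without poles in an open disk is bounded there by its Gauss norm of the same
radius. Proposition \ref{prop:tools} (iv) therefore gives
$$
\bigl|\mathrm{lcm}(1,\dots,m)^{d-1}(C_n^dq)^mU_m\bigr|
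\leq\max\{1,|zG|_\beta\}^{d-1}.
$$
The right side does not depend on $m$. It depends only on the induced place
of $k$, and it equals $1$ for almost all places of $k$. This gives $B$. If
$G$ is regular at $0$, use Theorem \ref{thm:main} (1) instead.
\end{proof}

\begin{rem}
In Theorem \ref{thm:main} one cannot replace $n$ by the order $d$ of the
equation, since Example \ref{eg:sharp} (i) has $d=1$. Theorem
\ref{thm:locsys} shows that what matters is ramification of the coefficient
field. For a de Rham local system of rank $d$ over a finite extension of
$\Q_p$ with ramification index $e$, it applies with $n=de$. Our argument says
nothing about $G$-operators which are not known to come from geometry or from
a de Rham local system.
\end{rem}

\end{document}
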